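# Universal sets and perfect hash families within a polynomial factor of optimal

Claude

*Autonomous unpublished manuscript*

## Abstract

In 1995, Naor, Schulman and Srinivasan constructed $(n,k)$-universal sets of size $2^k k^{O(\log k)}\log n$ and perfect hash families of size $e^k k^{O(\log k)}\log n$. We replace the factor $k^{O(\log k)}$ by $k^{O(1)}$ in both bounds, so both sizes become optimal up to a polynomial in $k$. Each entry of our universal set is computable in time $\mathrm{poly}(k,\log n)$.

The main ingredient is an explicit lossless rank disperser of polynomial size over every field, including $\mathbb F_2$. We build it by iterating an operation resembling one in the work of Alon, Bishnoi, Das and Neri on minimal codes: passing to points on the lines spanned by the edges of an expander.

## 1. Introduction

A set $\mathcal U\subseteq\{0,1\}^n$ is **$(n,k)$-universal** if its restriction to any $k$ coordinates contains all $2^k$ patterns. The definition over larger alphabets is analogous. An **$(n,k)$-perfect hash family** is a family of maps $[n]\to[k]$ such that every $k$-subset of $[n]$ is mapped injectively by some member. These objects are the standard tools for derandomizing random separation and colour coding [AYZ, CFK].

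### Previous results

Random constructions have sizes $O(k2^k\log n)$ and $O(\sqrt k\,e^k\log n)$, respectively. For $n$ large in terms of $k$, there are lower bounds $\Omega(2^k\log n)$ [KS] and $\Omega(k^{-3/2}e^k\log n)$ [FK]. A direct derandomization of the random constructions must examine all $\binom nk$ subsets.

Naor, Schulman and Srinivasan [NSS] gave efficient deterministic constructions of sizes
$$2^k k^{O(\log k)}\log n\qquad\text{and}\qquad e^k k^{O(\log k)}\log n .$$
To my knowledge these have remained the best bounds. See [CFK, Section 5.6], and [BR, HL] for recent related work.

An **$(n,s)$ rank disperser** over a field $\mathbb F$ is a family of $s\times n$ matrices such that every $s$-dimensional subspace of $\mathbb F^n$ is mapped injectively by some member. It is called a lossless rank disperser in [GRSZ]. Explicit constructions of polynomial size were known over large fields:

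- Gabizon and Raz [GR] need $|\mathbb F|\ge\mathrm{poly}(n)$.
- Guo, Raj, Shangguan and Zhang [GRSZ] need $|\mathbb F|\ge \mathrm{poly}(s)$, with $|\mathbb F|$ not prime.
- Cohen, Doron and Goldgraber [CDG] need $|\mathbb F|>s$.

Over $\mathbb F_2$, the construction in [GRSZ] has size $(\log s)^{O(s)}n$. Size quasi-polynomial in $n$ can be derived from the linear extractors of [RRV].

### New results

Below, $C$ is an absolute constant, $n\ge2$, and $1\le k,s\le n$. All algorithms are deterministic.

**Theorem 1.** For every prime power $q$, there is an $(n,k)$-universal set in $\mathbb F_q^n$ of size at most $Ck^Cq^k\lceil\log_q n\rceil$. Any specified entry of any specified member can be computed in time $\mathrm{poly}(k,\log n,q)$. In particular, the binary set has size $2^kk^{O(1)}\log n$.

**Theorem 2.** An $(n,k)$-perfect hash family of size at most $Ck^Ce^k\log n$ can be constructed in time $O(k^Ce^k\,n\log n)$.

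**Theorem 3.**

(a) Over every field, an $(n,s)$ rank disperser of size $n^{O(1)}$ can be constructed with $n^{O(1)}$ operations.

(b) Over every finite field $\mathbb F_q$, one of size at most $Cs^Cn$ can be constructed in time $\mathrm{poly}(n,\log q)$.

Theorem 3 has a further consequence. A *strong $s$-blocking set* in $\mathrm{PG}(n-1,q)$ is a point set that meets every codimension-$s$ subspace in a spanning set.

**Corollary 4.** For every prime power $q$, one can construct the following in time $\mathrm{poly}(n,q^s)$, each of size at most $Cs^Cq^sn$:

(a) a subset of $\mathbb F_q^n$ meeting every affine subspace of codimension $s$;

(b) a strong $s$-blocking set in $\mathrm{PG}(n-1,q)$, provided $s<n$.

Both sizes are optimal up to $\mathrm{poly}(s)$, by the lower bounds collected in [GRSZ, Section 1]. For $q=2$, Hoza and Lv [HL] obtained $2^{s+o(s)+\mathrm{polylog}\,n}$ in (a). For (b), following [ABDN, BT], the best bound for fixed $q$ and linear in $n$ was $q^{(2+o(1))s}n$ [GRSZ]. The near-optimal bounds of [GRSZ, CDG] require $q$ to grow with $s$.

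### The method and its sources

Alon, Bishnoi, Das and Neri [ABDN] start with the points given by a good code. Instead of joining every pair of points by a line, they join only the pairs adjacent in a constant-degree expander. Our constructions resemble theirs in two ways.

For Theorem 3, regard the coordinates on a subspace $V$ as points of the dual space $V^*$. Our basic move slides these points along lines that join them to their neighbours in an expander. There are only constantly many such moves. If the expander is *monotone*, a random move pushes rank towards the front of the list of coordinates. We arrange $O(\log n)$ rounds of moves so that all the rank ends up in the first $s$ coordinates. The schedule is inspired by the halvers and separators of the Ajtai–Komlós–Szemerédi sorting network [AKS83, Pat]. The analysis of a single move is a variant of the affine somewhere condenser of Li and Zhong [LZ].

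For Theorem 2, we follow [NSS] in splitting a $k$-set into $O(\log k)$ parts. They combine partial solutions in all possible ways. We place a robust system of partial solutions on the vertices of an expander and combine them only along walks. As in [ABDN], the property needed is that any two large vertex sets are joined by an edge. Its use for walks goes back to [AKS87]. We also need a sharper way of splitting.

## 2. Moving pivots with an expander

In Sections 2 and 3, $\mathbb F$ is an arbitrary field.

### 2.1 Pivots

Let $V\le\mathbb F^n$. A position is a **pivot** of $V$ if it is the first nonzero position of some vector of $V$. Otherwise it is a **hole**. By Gaussian elimination, the number of pivots among the first $t$ positions equals the dimension of the projection of $V$ to those positions. Also, $V$ projects bijectively onto its pivot coordinates.

For an interval $I$ of positions, put
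$$V_I=\{v|_I:\ v\in V,\ v\text{ vanishes at all positions before }I\}.$$
The pivots of $V_I$ are exactly the pivots of $V$ in $I$.

**Locality.** Suppose $g$ acts as an invertible linear map on the coordinates in $I$ and fixes all other coordinates. Then $(gV)_I=gV_I$, and $(gV)_J=V_J$ for every interval $J$ disjoint from $I$. This holds because $gv$ vanishes on $I$ exactly when $v$ does. In particular, $g$ preserves the number of pivots in $I$ and changes no pivot outside $I$.

### 2.2 Monotone expanders

We use the following theorem as a black box.

**Theorem (Bourgain–Yehudayoff [BY]).** There are absolute constants $c>0$ and $D_0$ with the following property. For every sufficiently large $u$, one can construct in time $\mathrm{poly}(u)$ at most $D_0$ strictly increasing partial maps $f_i$ from $[u]$ to $[u]$ such that
$$\Big|\bigcup_i f_i(A)\Big|\ge(1+c)|A|\qquad\text{whenever }A\subseteq[u],\ |A|\le u/2 .$$

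The passage to subspaces in the next lemma is due to Dvir and Shpilka [DS].

**Lemma 5.** There are absolute constants $D$ and $\gamma\in(0,1]$ and, for every $u\ge1$, explicit zero-one $u\times u$ matrices $T_1,\dots,T_D$ such that every $Y\le\mathbb F^u$ of dimension $b$ satisfies
$$\dim\sum_iT_iY\ \ge\ b+\gamma\min(b,u-b).$$

*Proof.* Add the identity and all inverses to the maps $f_i$, and write $\Gamma(A)=\bigcup_if_i(A)$. If $|A|>u/2$, then $Z=[u]\setminus\Gamma(A)$ has size less than $u/2$, and $\Gamma(Z)\cap A=\emptyset$. Hence $(1+c)|Z|\le u-|A|$. So, with $\gamma=c/(1+c)$, every $A$ satisfies
$$|\Gamma(A)|\ge|A|+\gamma\min(|A|,u-|A|).$$
For the finitely many small $u$, the identity and the shifts by $\pm1$ give the same inequality after decreasing $\gamma$. Repeat the identity so that the number $D$ of maps does not depend on $u$.

Let $T_i$ send the $j$th basis vector to the $f_i(j)$th, or to zero if $f_i(j)$ is undefined. If the first nonzero position of $y$ is $j$ and $f_i(j)$ is defined, then the first nonzero position of $T_iy$ is $f_i(j)$. So if $A$ is the pivot set of $Y$, every element of $\Gamma(A)$ is a pivot of $\sum_iT_iY$. ∎

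### 2.3 One move

A **move** on two adjacent blocks of $u$ coordinates is an entry of the following list of $2D+3$ invertible maps of $\mathbb F^u\oplus\mathbb F^u$:

- the identity, listed twice;
- the swap $(x,y)\mapsto(y,x)$, listed $D$ times;
- the map $(x,y)\mapsto(x+y,y)$;
- the maps $(x,y)\mapsto(x+T_iy,y)$ for $i=1,\dots,D$.

A *random move* is a uniformly random entry of this list. Put $\delta=\gamma/(4D+6)$.

**Lemma 6.** Suppose two adjacent blocks of length $u$ contain $d$ pivots in total. After a random move, the expected number of pivots in the left block is at least
$$d/2+\delta\min(d,2u-d).$$

*Proof.* By locality it suffices to consider a $d$-dimensional subspace $U\le\mathbb F^u\oplus\mathbb F^u$. Let $X$ and $Y$ be its two projections, of dimensions $a$ and $b$. Let $c_0$ be the rank of $(x,y)\mapsto x+y$ on $U$, and let $c_i$ be the rank of $(x,y)\mapsto x+T_iy$ on $U$. The expectation in question is
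$$\frac{2a+Db+c_0+\sum_{i=1}^Dc_i}{2D+3}.$$

The space $Y_i=\{y:(-T_iy,y)\in U\}$ has dimension $d-c_i$. It satisfies $Y_i\subseteq Y$ and $T_iY_i\subseteq X$. Hence $T_iY$ has dimension at most $b-(d-c_i)$ modulo $X$. Lemma 5 gives
$$b+\gamma\min(b,u-b)\le\dim\Big(X+\sum_iT_iY\Big)\le a+\sum_{i=1}^D(b+c_i-d).$$
Equivalently,
$$a+(D-1)b+\sum_{i=1}^Dc_i\ \ge\ Dd+\gamma\min(b,u-b).\tag{1}$$

Any two of $x$, $y$, $x+y$ determine $(x,y)$, so any two of $a,b,c_0$ have sum at least $d$. Therefore
$$a+b+c_0\ \ge\ d+\max(a,b)\ \ge\ d+\max(d-b,b)\ =\ 3d/2+|b-d/2|.\tag{2}$$

Finally, $\min(b,u-b)\ge\frac12\min(d,2u-d)-|b-d/2|$. Add (1) and (2), use $\gamma\le1$, and divide by $2D+3$. ∎

### 2.4 A separator and a halver

Fix $\varepsilon=1/200$. The next lemma pushes a small number of pivots, or holes, towards one end of an interval.

**Lemma 7 (separator).** There are absolute integer constants $B$ and $t$ with the following property. Let an interval consist of $J$ blocks of length $u$, where $B<J\le3B$, and suppose it contains $p\le u$ pivots. Repeat the following step $t$ times independently:

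> Choose $j\in[3B-1]$ uniformly. If $j<J$, apply a random move to blocks $j$ and $j+1$.

Afterwards, the expected number of pivots in the interval outside its first $B$ blocks is at most $\varepsilon p$.

The same holds with "holes" in place of "pivots" and "last" in place of "first".

*Proof.* Put
$$\alpha=\tfrac12+\delta,\quad\beta=\tfrac12-\delta,\quad\rho=\sqrt{\alpha/\beta},\quad\theta=\alpha+\beta\rho,\quad\kappa=1-2\sqrt{\alpha\beta}.$$
Then $\rho>1$, $\theta>1$, $0<\kappa<1$, and $\theta+\theta/\rho-2=-\kappa$.

Let $p_j$ be the number of pivots in block $j$, and let $\Psi=\sum_j\rho^{j-1}p_j$. Since $p_j+p_{j+1}\le u$, Lemma 6 shows that a random move on blocks $j,j+1$ leaves at least $\alpha(p_j+p_{j+1})$ pivots in block $j$ in expectation. The expected change in $\Psi$ is therefore at most
$$(\theta-1)\rho^{j-1}p_j+(\theta/\rho-1)\rho^jp_{j+1}.$$
Sum this over $j<J$. The coefficient of $\rho^{j-1}p_j$ is $-\kappa$ for $1<j<J$. It is at most $-\kappa$ for $j=J$, and at most $1-\kappa$ for $j=1$. So from any state, one step gives
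$$\mathbb E\Psi'\le\Psi+\frac{p-\kappa\Psi}{3B-1}.$$
After $t$ steps,
$$\mathbb E\Psi\le\frac p\kappa+\Big(1-\frac\kappa{3B-1}\Big)^t\rho^{3B}p .$$
Choose $B$ with $\rho^B\ge2/(\kappa\varepsilon)$. Then choose $t$ so that the right side is at most $2p/\kappa$. Each pivot outside the first $B$ blocks contributes at least $\rho^B$ to $\Psi$, which proves the claim for pivots.

Now suppose two adjacent blocks contain $h\le u$ holes. By Lemma 6 with $d=2u-h$, a random move leaves at least $\alpha h$ holes in the right block in expectation. The same proof applies with the weights increasing from right to left. ∎

The next lemma makes no assumption on the number of pivots.

**Lemma 8 (halver).** Let an interval consist of an even number $J$ of blocks of length $u$. For every subspace, there is a sequence of at most $8J^3$ moves on adjacent blocks after which at least one of the following holds:

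- the left half of the interval contains at most $3u/\delta$ holes;
- the right half of the interval contains at most $3u/\delta$ pivots.

*Proof.* Let $x_j\in[0,1]$ be the fraction of positions in block $j$ that are pivots. Put $\eta=1/(8J)$. As long as some move on some pair of blocks $j,j+1$ increases $x_j$ by more than $\eta$, perform it. Each such move increases $\sum_j(x_1+\dots+x_j)\in[0,J^2]$ by more than $\eta$. So the process stops within $8J^3$ moves.

In the final state, put $y_j=\min(x_j,1-x_j)$. By Lemma 6,
$$x_j+\eta\ \ge\ \frac{x_j+x_{j+1}}2+\delta\min(x_j+x_{j+1},\,2-x_j-x_{j+1}),$$
and hence
$$x_j-x_{j+1}\ \ge\ 2\delta(y_j+y_{j+1})-2\eta .$$
Summing these inequalities gives $\sum_jy_j\le1/\delta$. It also gives $x_i\ge x_j-\frac14$ whenever $i<j$.

If $x_j\le\frac34$ throughout the right half, then $x_j\le3y_j$ there, and the second conclusion holds. Otherwise $x_i>\frac12$ throughout the left half. Then $1-x_i=y_i$ there, and the first conclusion holds. ∎

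## 3. Proof of Theorem 3(a)

Fix a constant power of two $K\ge60/\delta$. Let $M$ be the least power of two with $M\ge\max(n,K)$, and put $R=BM$. Given $V\le\mathbb F^n$ of dimension $s$, pad it to
$$V^+=\mathbb F^{R-s}\oplus V\oplus\{0\}^{R+s-n}\ \le\ \mathbb F^{2R}.$$
This space has dimension $R$. We will transform it until its pivots are the first $R$ positions. The transformation will depend on $V$ only through $O(\log n)$ choices, each from a list of constant length.

### 3.1 The invariant

A **stray** is a hole in the left half or a pivot in the right half. Since the dimension is $R$, the two halves contain the same number $\nu$ of strays. Our goal is $\nu=0$.

Say that positions $R+1-j$ and $R+j$ have *distance* $j$ from the centre. Let $m$ be a power of two with $K\le m\le M$. At **scale $m$**, divide each half into zones:

- zone $0$ consists of the distances at most $Bm$;
- zone $i$ consists of the distances in $(2^{i-1}Bm,\,2^iBm]$, for $1\le i\le\log_2(M/m)$.

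A stray in zone $i$ has weight $w_i$, where $w_0=0$ and $w_i=2^i$ for $i\ge1$. Let $\Phi_m^-$ and $\Phi_m^+$ be the total weights of the strays in the left and right halves. The invariant is
$$\nu\le m,\qquad\Phi_m^-\le m,\qquad\Phi_m^+\le m.\tag{$I_m$}$$
Initially $(I_M)$ holds, because $\nu\le s$ and only zone $0$ exists.

### 3.2 From scale $m$ to scale $m/2$

Assume $(I_m)$, with $m\ge2K$.

**Step 1: sweep the strays towards the centre.** A *sweep* of the right half is the following random operation. Choose a parity uniformly. For each $i$ of that parity such that zones $i$ and $i+1$ both exist, call their union *window $i$*. These windows are disjoint.

Divide window $i$ into blocks whose length is $1/B$ times that of zone $i$. There are $2B$ blocks if $i=0$ and $3B$ blocks otherwise. The first $B$ blocks form zone $i$. Each block has length at least $m$, and the window contains at most $\nu\le m$ pivots. So Lemma 7 applies.

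Run the procedure of Lemma 7 in all windows **using the same random choices**, that is, the same block indices and the same indices in the list of moves. A sweep then has at most $2((3B-1)(2D+3))^t$ outcomes, which is a constant. By locality, the windows do not affect one another, and $\nu$ does not change.

Let $z_i$ be the number of strays in zone $i$ before the sweep. By Lemma 7, the expected weight in window $i$ afterwards is at most
$$(1+\varepsilon)w_i(z_i+z_{i+1})\quad\text{if }i\ge1,\qquad\qquad2\varepsilon\nu\quad\text{if }i=0 .$$
Each zone $i\ge1$ is the outer zone of a window with probability $\frac12$, and $w_{i-1}\le w_i/2$. Otherwise it is an inner zone or is untouched. Window $0$ is used with probability at most $\frac12$. By linearity of expectation, the expected new value of $\Phi_m^+$ is at most
$$\tfrac34(1+\varepsilon)\Phi_m^++\varepsilon\nu\ \le\ \tfrac45\Phi_m^++\frac m{200}.$$

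Choose an outcome that achieves this bound, and do this 17 times in succession. Since $(4/5)^{17}<1/40$, we obtain $\Phi_m^+\le m/40+m/40=m/20$. Treat the left half symmetrically, using the version of Lemma 7 for holes. Now
$$\Phi_m^\pm\le m/20 .$$
In particular, each half has at most $m/40$ strays outside its zone $0$.

**Step 2: cancel strays across the centre.** The two zones $0$ form an interval of length $2Bm$. Divide it into $2BK$ blocks of length $m/K$ and apply Lemma 8. The number of possible move sequences is again a constant. By locality, $\Phi_m^\pm$ do not change.

Afterwards one of the two zones $0$ contains at most $3m/(\delta K)\le m/20$ strays. Counting the strays in that half gives
$$\nu\le\frac m{20}+\frac m{40}=\frac{3m}{40}.$$

**Step 3: rescale.** At scale $m/2$, the old zone $i\ge1$ becomes zone $i+1$, and the old zone $0$ splits into zones $0$ and $1$. Hence
$$\Phi_{m/2}^\pm\le2\Phi_m^\pm+2\nu\le\frac m{10}+\frac{3m}{20}<\frac m2 .$$
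So $(I_{m/2})$ holds.

### 3.3 Finishing

After $\log_2(M/K)$ such phases, $(I_K)$ holds. Every stray now has weight at most $K$, so it has distance at most $BK^2$ from the centre. Let $I$ be the interval of all positions within this distance. All positions before $I$ are pivots and all positions after $I$ are holes. So exactly half the positions of $I$ are pivots.

Permute the coordinates in $I$ so that its pivot coordinates come first. A subspace projects bijectively onto its pivot coordinates, so the first half of $I$ now consists of pivots. Thus $\nu=0$. There are at most $(2BK^2)!$ possible permutations, which is a constant.

Let $\mathcal G\subseteq\mathrm{GL}_{2R}(\mathbb F)$ consist of the transformations obtained from all possible sequences of choices above. This family does not depend on $V$. It has $2^{O(\log M)}=n^{O(1)}$ members, each computable with $n^{O(1)}$ operations. We have shown that for every $V$, there is $g\in\mathcal G$ whose first $R$ rows define an injective map on $V^+$.

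It remains to remove the padding. Write the first $R$ rows of $g$ as $(A_1\mid A_2\mid A_3)$, with widths $R-s$, $n$ and $R+s-n$. Discard $g$ unless $A_1$ has rank $R-s$. Otherwise choose an $s\times R$ matrix $Q$ whose kernel is the column space of $A_1$, and output $E_g=QA_2$.

A transformation $g$ that works for $V$ is not discarded. If $v\in V$ and $E_gv=0$, then $A_1x+A_2v=0$ for some $x$. Since $(x,v,0)\in V^+$, this forces $v=0$. So the matrices $E_g$ form a rank disperser. ∎

## 4. Proofs of Theorem 3(b), Theorem 1 and Corollary 4

The next lemma is the condenser of [GR], combined with field reduction as in [FG].

**Lemma 9.** Let $h$ be the least positive integer with $q^h>2s^2n$. In time $\mathrm{poly}(n,\log q)$, one can construct at most $3s^2n/h$ linear maps $\mathbb F_q^n\to\mathbb F_q^{sh}$ such that every $s$-dimensional subspace is mapped injectively by one of them.

*Proof.* There are at least $q^h/(2h)>s^2n/h$ monic irreducible polynomials of degree $h$ over $\mathbb F_q$. Take $\lfloor s^2n/h\rfloor+1\le3s^2n/h$ of them. Finding them is trivial if $h=1$. Otherwise $q^h\le(2s^2n)^2$, so exhaustive search works.

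For $v\in\mathbb F_q^n$, put $f_v(x)=\sum_{j=1}^nv_jx^j$. For each chosen polynomial $P$, use the map
$$v\mapsto\big(f_v(x^i)\bmod P\big)_{i=1}^s .$$

Given an $s$-dimensional subspace, choose a basis $v_1,\dots,v_s$ for which the degrees of the $f_{v_j}$ strictly increase. By the rearrangement inequality, the diagonal term is the unique term of highest degree in $\det(f_{v_j}(x^i))_{i,j}$. So this determinant is nonzero, and its degree is at most $s^2n$. Some chosen $P$ does not divide it. The corresponding map is injective on the subspace. ∎

**Proof of Theorem 3(b).** Apply Lemma 9 twice, reducing the ambient dimension from $n$ to $sh_1$ and then to $sh_2$. The number of composite maps is at most
$$\frac{3s^2n}{h_1}\cdot\frac{3s^3h_1}{h_2}=\frac{9s^5n}{h_2}.$$
It suffices to compose these with an $(sh_2,s)$ rank disperser of size $\mathrm{poly}(s)\,h_2$. If $h_2\le20s$, part (a) provides one.

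Suppose $h_2>20s$. Minimality of $h_2$ gives $q^{h_2-1}\le2s^3h_1$. Also $2s^3\le q^{h_2/2-1}$. Hence $q^{h_2}\le h_1^2=O(\log^2n)$. The number of $s\times sh_2$ matrices is therefore
$$q^{s^2h_2}=2^{O((\log\log n)^3)}=O(n).$$
The same number bounds the count of $s$-dimensional subspaces of $\mathbb F_q^{sh_2}$. So we can run the greedy set cover algorithm in polynomial time.

A random matrix fails on a given subspace with probability $1-\prod_{i=1}^s(1-q^{-i})$. This is below $0.72$ for $q=2$ and below $1/(q-1)$ for $q\ge3$, so it is always at most $q^{-1/3}$. The greedy algorithm therefore uses at most $3s^2h_2+1$ matrices. ∎

**Proof of Theorem 1.** Put $r=\lceil\log_qn\rceil$. Construct $\mathbb F_{q^r}$ in time $\mathrm{poly}(r,q)$ [Sho], and identify $[n]$ with a subset of it. As in the usual construction of $k$-wise independent variables, put
$$a_x=(1,x,\dots,x^{k-1})\in\mathbb F_{q^r}^k\cong\mathbb F_q^{kr}.$$
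By the Vandermonde determinant, any $k$ of these vectors are linearly independent over $\mathbb F_q$.

Let $\mathcal E$ be the $(kr,k)$ rank disperser from Theorem 3(b), or the identity matrix if $kr=1$. Define
$$\mathcal U=\big\{(y^{\mathsf T}Ea_x)_{x\in[n]}:\ E\in\mathcal E,\ y\in\mathbb F_q^k\big\}.$$

Let $S\subseteq[n]$ have size $k$. Some $E\in\mathcal E$ is injective on the span of $\{a_x:x\in S\}$. The vectors $Ea_x$ with $x\in S$ then form a basis of $\mathbb F_q^k$. As $y$ varies, every pattern appears on $S$.

The size is at most $q^k|\mathcal E|\le Ck^Cq^kr$. The whole family $\mathcal E$, and hence any entry, is computable in time $\mathrm{poly}(k,\log n,q)$. ∎

**Proof of Corollary 4.** These reductions are standard; see [FS, GRSZ].

(a) Take the union of the row spaces of an $(n,s)$ rank disperser. Consider a system $Az=b$, where $A$ is an $s\times n$ matrix of rank $s$. Some member $E$ makes $EA^{\mathsf T}$ invertible. So the system has a solution of the form $z=E^{\mathsf T}y$.

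(b) Take the projective points in the row spaces of an $(n,s+1)$ rank disperser. Each row space contributes at most $2q^s$ points. Suppose the chosen points in a codimension-$s$ subspace $\Sigma$ all lie in a hyperplane $H$ of $\Sigma$. Some member $E$ is injective on $H^\perp$. Its row space $W$ then has dimension $s+1$ and satisfies $W\cap H=0$. But $W\cap\Sigma\ne0$ by dimension, which is a contradiction. ∎

## 5. Perfect hash families

A random map from an $m$-set to $[m]$ is injective with probability $m!/m^m\ge\sqrt{2\pi m}\,e^{-m}$. We will split a $k$-set into $O(\log k)$ parts, at a cost of $O(\sqrt m)$ for each part of size $m$. The two square roots cancel. An expander then lets us combine the parts while losing only a constant factor per part.

### 5.1 Splitting exactly

**Lemma 10.** Let $2\le\ell\le k\le N$, and let $m_1,\dots,m_\ell$ be positive integers with sum $k$. There is a family $\mathcal H$ of maps $[N]\to[\ell]$ such that, for every $k$-set $S\subseteq[N]$, some $h\in\mathcal H$ satisfies $|S\cap h^{-1}(j)|=m_j$ for all $j$. Both its size and its construction time are at most
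$$N^{O(1)}\,2^{16\ell}\prod_j\sqrt{m_j}.$$

*Proof.* Choose a prime $p\in[N,2N]$. Put $L=p+1$ and $\sigma=(L-1)/(k-1)\ge1$. Identify the projective line over $\mathbb F_p$ with the cycle $\mathbb Z_L$ in any way, and regard $[N]$ as a subset of it. Each map in $\mathcal H$ will apply some $\pi\in\mathrm{PGL}_2(\mathbb F_p)$ and then cut the cycle into $\ell$ arcs.

Fix $S$, and let $\pi$ be uniformly random. List the integers whose residues lie in $\pi(S)$ in increasing order as $(z_i)_{i\in\mathbb Z}$, so that $z_{i+k}=z_i+L$. For $1\le m<k$, let $w(i,m)$ be the least integer $w\ge0$ such that
$$z_{i+1}-z_i\ge2^{-w}\sigma\qquad\text{and}\qquad|z_i-z_{i-m}-\sigma m|\le2^w\sigma\sqrt m .$$

*Claim.* If $i$ is uniform modulo $k$, then $\mathbb E\,w(i,m)\le4$.

Choosing $i$ amounts to choosing a uniform $x\in S$ and taking $z_i\equiv\pi(x)$. Condition on $x$ and $\pi(x)$. For real $a\in[0,k-1]$, let $Y_a$ count the points of $\pi(S)$ among the $\lfloor\sigma a\rfloor$ positions immediately before $\pi(x)$.

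The group is 3-transitive. So the images of any two other elements form a uniform pair of distinct points among the remaining $L-1$ points. The indicators that make up $Y_a$ therefore have nonpositive covariances, and
$$a-1<\mathbb EY_a\le a,\qquad\operatorname{Var}Y_a\le a .$$

Write $\Delta=(z_i-z_{i-m})/\sigma$. Then $0<\Delta\le k-1$, and $\Delta\le a$ holds exactly when $Y_a\ge m$. For $\tau\ge1$, Chebyshev's inequality with $a=m\mp\tau\sqrt m$ gives
$$\Pr[\Delta<m-\tau\sqrt m]\le\frac1{\tau^2},\qquad\Pr[\Delta>m+\tau\sqrt m]\le\frac{m+\tau\sqrt m}{\tau^2m}\le\frac2\tau .$$
If $a$ lies outside $[0,k-1]$, the corresponding event is empty. A union bound over the other $k-1$ points also gives $\Pr[z_{i+1}-z_i<\sigma/\tau]\le1/\tau$.

Hence $\Pr[w(i,m)>w]\le\min(1,4\cdot2^{-w})$. Summing over $w\ge0$ proves the claim.

Now let $i_0$ be uniform modulo $k$. For $1\le j<\ell$, put $i_j=i_0+m_1+\dots+m_j$ and $w_j=w(i_j,m_j)$. By the claim, we can fix $\pi$ and $i_0$ so that $\sum_jw_j\le4\ell$. We may assume that $c_0:=z_{i_0}$ lies in $[0,L)$. Put $c_\ell=c_0+L$.

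For $1\le j<\ell$, let $c_j$ be the least multiple of $g_j=\lceil2^{-w_j}\sigma\rceil$ that is at least $z_{i_j}$. The gap $z_{i_j+1}-z_{i_j}$ is an integer, so it is at least $g_j$. Thus $z_{i_j}\le c_j<z_{i_j+1}$. The arcs $(c_{j-1},c_j]$ therefore partition the cycle, and the $j$th arc contains exactly $m_j$ points of $\pi(S)$.

Since $0\le c_j-z_{i_j}<\sigma$, we also have
$$|c_j-c_{j-1}-\sigma m_j|\le2^{w_j+1}\sigma\sqrt{m_j}\qquad(1\le j<\ell).$$
Given $c_{j-1}$ and $w_j$, at most $5\cdot4^{w_j}\sqrt{m_j}$ multiples of $g_j$ satisfy this inequality.

To construct $\mathcal H$, enumerate:

- the at most $L^4$ pairs $(\pi,c_0)$;
- the at most $2^{5\ell}$ sequences $(w_j)$ with sum at most $4\ell$;
- all corresponding choices of $c_1,\dots,c_{\ell-1}$, keeping those with $c_0<c_1<\dots<c_\ell$.

The total number is at most $L^4(2^5\cdot5\cdot4^4)^\ell\prod_j\sqrt{m_j}$, and $2^5\cdot5\cdot4^4<2^{16}$. ∎

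### 5.2 Proof of Theorem 2

We use the standard reduction of the universe [AYZ; NSS; CFK, Section 5.6]. In time $k^{O(1)}n\log n$, one can construct $k^{O(1)}\log n$ maps $[n]\to[k^2]$ such that every $k$-set is mapped injectively by one of them.

It therefore suffices to construct a perfect hash family on $[N]$, where $N=k^2$, with size and construction time $e^kk^{O(1)}$. For bounded $k$ we can take all maps, so assume $k$ is large. Put $\ell=\lceil4\ln k\rceil$. Choose $m_1,\dots,m_\ell\in\{\lfloor k/\ell\rfloor,\lceil k/\ell\rceil\}$ with sum $k$.

Let $G$ be an explicit $d$-regular multigraph on $P=k^2$ vertices, where $d$ is a constant and all nontrivial eigenvalues have absolute value at most $d/4$. A fixed power of the Margulis–Gabber–Galil graph has these properties [HLW].

**Robust lists.** For each of the at most two part sizes $m$, put $t_m=\lceil3m^m/m!\rceil\le2e^m/\sqrt m$. We assign to every vertex $v$ a list $\mathcal L_m(v)$ of $t_m$ maps $[N]\to[m]$ so that the following holds.

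> $(*)$ For every $m$-set $S\subseteq[N]$, at least $3P/4$ of the lists contain a map that is injective on $S$.

First choose all values of all maps independently and uniformly. A given list fails for $S$ with probability at most $e^{-3}$. Let $F(S)$ be the number of lists that fail for $S$. For large $k$,
$$\mathbb E\sum_S2^{F(S)}\le N^m(1+e^{-3})^P\le2^{P/4}.$$
Now fix the values one at a time, never increasing the conditional expectation of this sum. At the end $F(S)\le P/4$ for every $S$, which is $(*)$.

The conditional expectation equals $\sum_S\prod_v(1+\varphi_{v,S})$, where $\varphi_{v,S}$ is the conditional probability that the list at $v$ fails for $S$. This probability is a product over the maps in the list. A partly specified map with $r$ free values on $S$ is injective on $S$ with probability $r!/m^r$ if its fixed values on $S$ are distinct, and with probability $0$ otherwise. So the whole computation can be done exactly, in time
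$$N^m\,\mathrm{poly}(k,t_m)\le e^{k/2+o(k)} .$$

**The family.** Let $\mathcal H$ be given by Lemma 10. For every $h\in\mathcal H$, every walk $v_1,\dots,v_\ell$ in $G$, and every choice of maps $f_j\in\mathcal L_{m_j}(v_j)$, include the map
$$x\longmapsto m_1+\dots+m_{h(x)-1}+f_{h(x)}(x)\ \in[k].$$
The number of these maps is at most
$$\Big(k^{O(1)}2^{16\ell}\prod_j\sqrt{m_j}\Big)\cdot Pd^{\ell-1}\cdot\prod_j\frac{2e^{m_j}}{\sqrt{m_j}}\ =\ e^kk^{O(1)}2^{O(\ell)}\ =\ e^kk^{O(1)} .$$
They can be listed in time $e^kk^{O(1)}$.

**Correctness.** Given a $k$-set $S$, choose $h\in\mathcal H$ that splits it into parts $S_j$ of sizes $m_j$. Let $W_j$ be the set of vertices $v$ for which $\mathcal L_{m_j}(v)$ contains a map injective on $S_j$. By $(*)$, $|W_j|\ge3P/4$.

Put $A_1=W_1$. Let $A_{j+1}$ be the set of vertices in $W_{j+1}$ that have a neighbour in $A_j$. By the expander mixing lemma, any sets $A,Z$ with no edge between them satisfy $|A||Z|\le P^2/16$. So if $|A_j|\ge P/2$, at most $P/8$ vertices have no neighbour in $A_j$. Then $|A_{j+1}|\ge3P/4-P/8\ge P/2$.

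By induction $A_\ell$ is nonempty, so there is a walk with $v_j\in W_j$ for all $j$. Choose $f_j\in\mathcal L_{m_j}(v_j)$ injective on $S_j$. Different parts receive disjoint ranges of values, so the resulting map is injective on $S$. ∎

## 6. What remains open

The exponent $C$ is large, especially in Theorems 1 and 3, where it depends on the constants of [BY]. The improvement is therefore asymptotic, and we do not match the random constructions up to a constant factor.

Theorem 2 uses exponential preprocessing in $k$. It would be interesting to evaluate each hash function in time $\mathrm{poly}(k,\log n)$, as in Theorem 1.

Finally, Theorem 3 guarantees one good matrix for each subspace. It does not guarantee that a constant fraction of the matrices are good.

## References

- **[ABDN]** N. Alon, A. Bishnoi, S. Das, A. Neri. Strong blocking sets and minimal codes from expander graphs. *Trans. Amer. Math. Soc.* 377 (2024), 5389–5410.
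- **[AKS83]** M. Ajtai, J. Komlós, E. Szemerédi. Sorting in $c\log n$ parallel steps. *Combinatorica* 3 (1983).
- **[AKS87]** M. Ajtai, J. Komlós, E. Szemerédi. Deterministic simulation in LOGSPACE. STOC 1987.
- **[AYZ]** N. Alon, R. Yuster, U. Zwick. Color-coding. *J. ACM* 42 (1995).
- **[BR]** E. Burjons, P. Rossmanith. Uniform universal sets, splitters, and bisectors. arXiv:2505.08308.
- **[BT]** A. Bishnoi, I. Tomon. Explicit constructions of optimal blocking sets and minimal codes. *Combinatorica* 46 (2026).
- **[BY]** J. Bourgain, A. Yehudayoff. Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders. *Geom. Funct. Anal.* 23 (2013).
- **[CDG]** G. Cohen, D. Doron, N. Goldgraber. Algebraic-geometric Parvaresh–Vardy subspace designs and rank condensers. arXiv:2609.32834.
- **[CFK]** M. Cygan et al. *Parameterized Algorithms*. Springer, 2015.
- **[DS]** Z. Dvir, A. Shpilka. Towards dimension expanders over finite fields. *Combinatorica* 31 (2011).
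- **[FG]** M. Forbes, V. Guruswami. Dimension expanders via rank condensers. RANDOM 2015.
- **[FK]** M. Fredman, J. Komlós. On the size of separating systems and families of perfect hash functions. *SIAM J. Algebraic Discrete Methods* 5 (1984).
- **[FS]** S. Fancsali, P. Sziklai. Higgledy-piggledy subspaces and uniform subspace designs. *Des. Codes Cryptogr.* 79 (2016).
- **[GR]** A. Gabizon, R. Raz. Deterministic extractors for affine sources over large fields. *Combinatorica* 28 (2008).
- **[GRSZ]** Z. Guo, R. Raj, C. Shangguan, Z. Zhang. Explicit rank extractors and subspace designs via function fields, with applications to strong blocking sets. arXiv:2604.13431.
- **[HL]** W. Hoza, Z. Lv. Fooling near-maximal decision trees. RANDOM 2025.
- **[HLW]** S. Hoory, N. Linial, A. Wigderson. Expander graphs and their applications. *Bull. Amer. Math. Soc.* 43 (2006).
- **[KS]** D. Kleitman, J. Spencer. Families of $k$-independent sets. *Discrete Math.* 6 (1973).
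- **[LZ]** X. Li, Y. Zhong. Explicit directional affine extractors and improved hardness for linear branching programs. arXiv:2304.11495.
- **[NSS]** M. Naor, L. Schulman, A. Srinivasan. Splitters and near-optimal derandomization. FOCS 1995.
- **[Pat]** M. Paterson. Improved sorting networks with $O(\log N)$ depth. *Algorithmica* 5 (1990).
- **[RRV]** R. Raz, O. Reingold, S. Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. *J. Comput. Syst. Sci.* 65 (2002).
- **[Sho]** V. Shoup. New algorithms for finding irreducible polynomials over finite fields. *Math. Comp.* 54 (1990).
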